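\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\db}{\bar\partial}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\title[Natural boundaries on threefolds]{Natural boundaries of vector fields with single-valued solutions on complex threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider rational vector fields on projective threefolds whose solutions are single-valued and have a natural boundary. We prove that if the singular sets of the solutions are connected (or, more generally, uniformly perfect with a common constant) then, up to a map of degree at most two, the vector field is the Schwarzian equation of a Kleinian automorphic function. In particular, the natural boundary moves by M\"obius transformations. This rigidity fails in dimension five.
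\end{abstract}

\maketitle

\section{Introduction}

A solution of an algebraic differential equation may cease to exist beyond a curve. The equations of Halphen, Chazy and Ramanujan are polynomial vector fields on~$\C^3$ whose general solution is single-valued and is defined on one side of a circle that depends on the initial condition. Dimension three is the first in which this can happen~\cite[section~1]{G19}:

\begin{theorem}[Guillot]\label{surf}
If $\phi:\Omega\to S$ is a univalent maximal solution of a meromorphic vector field on a compact K\"ahler surface~$S$, then $\C\setminus\Omega$ is countable.
\end{theorem}

The classical examples come from the following construction. Let $\Gamma$ be a finitely generated nonelementary Kleinian group, and $\Omega_0$ an invariant component of its domain of discontinuity. The quotient $\Omega_0/\Gamma$ is a compact curve~$C$ minus a finite set. Let $J:\Omega_0\to C$ be the projection. The maps
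\[t\mapsto J\left(\frac{at+b}{ct+d}\right)\]
are the solutions of an algebraic equation $\{f;t\}+R(f)f'^2=0$, where the braces denote the Schwarzian derivative. This equation is a rational vector field~$X_\Gamma$ on the threefold~$M_C$ of $2$-jets of parametrized curves in~$C$. We call it an \emph{automorphic vector field}. Our main result is a converse to this construction.

To state it, let $X$ be a rational vector field on a projective threefold~$M$. Suppose that $X$ is holomorphic and \emph{semicomplete} on a Zariski-open set~$U$: for each $p\in U$, the maximal solution $\phi_p:\Omega_p\to U$ with $\phi_p(0)=p$ is defined on a domain $\Omega_p\subset\C$. The \emph{essential singular set} $\Sigma_p\subset\PP^1$ is the set of points in no neighborhood of which $\PP^1\setminus\Omega_p$ is polar. Thus poles and isolated essential singularities are disregarded, and $\Sigma_p$ is empty if $\C\setminus\Omega_p$ is countable. A perfect compact set is \emph{uniformly perfect} with constant~$c$ if the annuli that separate it have modulus at most~$c$. This is automatic for connected sets, which no annulus separates.

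\begin{mainthm}
Let $X$ be a rational vector field on a projective threefold~$M$, holomorphic and semicomplete on a nonempty Zariski-open set~$U$. Suppose that $\Sigma_p$ is nonempty and connected for every $p\in U$ or, more generally, that these sets are nonempty and uniformly perfect with a common constant. Then there exist an automorphic vector field~$X_\Gamma$ and a dominant rational map $M\dashrightarrow M_C$, of degree one or two, that maps $X$ to~$X_\Gamma$. For $p$ in a Zariski-open set, $\Sigma_p$ is the image of $\PP^1\setminus\Omega_0$ under a M\"obius transformation.
\end{mainthm}

Nothing is assumed about the growth of the solutions, the singularities of~$X$, or the existence of a symmetry. The automorphic vector fields satisfy the hypothesis, since their limit sets are uniformly perfect~\cite{Can}. The theorem applies to the vector field defined by any irreducible autonomous equation $F(w,w',w'',w''')=0$, whatever its degree in~$w'''$.

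Chazy found natural boundaries in his study of polynomial third-order equations~\cite{Ch}, and Guillot related those of Halphen and Chazy to actions of $\mathrm{SL}(2,\C)$ \cite{G07,G12}. In his terminology, $X$ is \emph{of Halphen type} if, with two other rational vector fields, it forms a standard basis of $\mathfrak{sl}(2,\C)$. In~\cite[section~2.3]{G18} he raised the problem of whether natural boundaries occur in dimension three outside this class. We obtain the following answer for semicomplete vector fields.

\begin{corollary}
Under the hypotheses of the Main Theorem, $X$ is of Halphen type. If the sets $\Sigma_p$ are connected, the natural boundary of the general solution is either a circle or a continuum of Hausdorff dimension greater than one.
\end{corollary}

The Lie algebra is constructed in section~\ref{sec:aut}. The second assertion follows because $\partial\Omega_0$ is the limit set of~$\Gamma$, to which the theorem of Bishop and Jones applies~\cite{BJ}.

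We do not treat singular sets lacking a common constant of uniform perfectness, nor vector fields for which only some solutions are single-valued. The common constant cannot simply be dropped from the statement (example~\ref{ex:exp}). The dimension also matters: in example~\ref{ex:five} we construct semicomplete vector fields on fivefolds whose natural boundaries are quasicircles of varying shape.

The proof studies the Bergman kernel of~$\Omega_p$ as a function of~$p$. Its logarithm is plurisubharmonic (section~\ref{sec:berg}). Two applications of Bott's vanishing argument show that its curvature has rank one (section~\ref{sec:bott}). The kernel of the curvature is then an algebraic foliation of codimension one, transverse to~$X$ and transversely projective (section~\ref{sec:proj}). Finally, the leaves of this foliation are algebraic, and its space of leaves is the curve~$C$ (section~\ref{sec:aut}).

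Several ingredients have known sources. The plurisubharmonicity is Berndtsson's theorem~\cite{Be}, proved by the method of Guan and Zhou~\cite{GZ}. Brunella obtained a holomorphic foliation from the kernel of the curvature of the leafwise Poincar\'e metric on surfaces~\cite{Br}. Deroin and Guillot applied Bott's argument to foliated affine and projective structures on compact manifolds~\cite{DG}. Here we apply it on an open manifold, to nonsmooth forms, which are controlled by the univalence of the solutions. This avoids any resolution of the singularities of~$X$.

We assume familiarity with basic pluripotential theory, and refer to~\cite{GR,G19} for semicomplete vector fields.

\section{Preliminaries}

\subsection{Conventions}
Semicompleteness on a dense Zariski-open set implies semicompleteness wherever $X$ is holomorphic, on any birational model, and it passes to invariant submanifolds~\cite[sections~2 and~4]{GR}. Shrinking $U$ removes a discrete subset from~$\Omega_p$ and does not change~$\Sigma_p$. We may thus suppose that $U\subset\C^N$ is a smooth affine variety on which $X$ does not vanish. Put $\widehat\Omega_p=\PP^1\setminus\Sigma_p$.

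We write $dd^c=i\partial\db$, $\varrho=\frac12\log(1+|p|^2)$ and $\omega=dd^c\varrho$. A function has \emph{logarithmic growth} if it is bounded above by $C\varrho+C$. Since $X$ is polynomial, $\Omega_p$ contains the disk $|t|<e^{-C\varrho(p)-C}$.

Let $\psi_1,\psi_2,\psi_3$ be plurisubharmonic (psh) functions of logarithmic growth on~$U$. After subtracting a multiple of~$\varrho$, they extend as quasi-psh functions to a smooth compactification. Hence the nonpluripolar mass $\int_U dd^c\psi_1\wedge dd^c\psi_2\wedge dd^c\psi_3$ is finite. We will use its \emph{monotonicity}~\cite[Thm.~1.1]{DDL}: the mass does not increase if each $\psi_i$ is replaced by a psh function $\psi_i'\le\psi_i+C$.

\subsection{Bergman kernels of plane domains}
Let $\Omega\subset\PP^1$ be a domain containing~$0$, and let $B(t)|dt|^2$ be its Bergman kernel on the diagonal. It is unchanged by the removal of a closed polar set. The functionals $\delta_j(f\,dt)=f^{(j)}(0)$, $0\le j\le2$, on square-integrable holomorphic forms have Gram matrix
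\[B_{jk}=\langle\delta_j,\delta_k\rangle=\partial_t^j\db_t^{\,k}B(0).\]
Put $u=\frac12\log B_{00}$ and $\beta=B_{10}/(2B_{00})$. In the M\"obius coordinate $\tau=e^ut/(1-\beta t)$, both quantities become zero. Denote by $\delta_j^\natural$ and $B^\natural$ the functionals and the matrix in this coordinate.

\begin{lemma}\label{geom}
If $\PP^1\setminus\Omega$ is nonempty and uniformly perfect with constant~$c$, then $B^\natural$ belongs to a compact set of positive definite matrices that depends only on~$c$. Moreover, $e^u$ is comparable to the diameter of $E=\{1/t: t\notin\Omega\}$, and $|\beta|\le Ce^u$ if $\infty\notin\Omega$.
\end{lemma}

\begin{proof}
The M\"obius maps fixing $t=0$ act affinely on~$E$. We may thus suppose that $E$ contains~$0$ and has diameter one; if $\infty\notin\Omega$, a homothety suffices for this. Then $\Omega$ contains the unit disk, so $(B_{jk})$ is bounded above.

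By uniform perfectness, $E$ contains points $a_0,\dots,a_3$ whose mutual distances are bounded below, and $E\cap\{|a-a_i|\le r\}$ has capacity at least $c'r$ for $r\le1$~\cite{Po}. Let $\mu_i$ be the equilibrium measure of this set. For $i=1,2,3$, the Cauchy transform of $\mu_i-\mu_0$ defines a holomorphic form on~$\Omega$ with expansion
\[\sum_{k\ge1}\Big(\int a^k\,d(\mu_i-\mu_0)\Big)t^{k-1}dt.\]
Its squared norm is a constant multiple of the energy of $\mu_i-\mu_0$, and is bounded in terms of~$c$ and~$r$. For a small fixed~$r$, the determinant of the $2$-jets of these three forms is close to the Vandermonde determinant of the~$a_i$. Hence $(B_{jk})$ is bounded below. In particular $u$ and $\beta$ are bounded, and all the assertions follow.
\end{proof}

\subsection{Calculus with bounded plurisubharmonic functions}\label{calc}
Let $f=(f_1,\dots,f_r)$ be locally bounded psh functions on a threefold. An \emph{expression} in~$f$ is a finite sum of terms, each the product of a smooth function of $(f,p)$, a smooth form, and some of the forms $\partial f_i$, $\db f_i$, $\partial\db f_i$.

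\begin{lemma}\label{limit}
Let $f^\epsilon$ be local smooth psh regularizations decreasing to~$f$. Every expression in~$f^\epsilon$ converges weakly to a current of order zero, independent of the regularization. Multiplication by a continuous function of $(f,p)$ commutes with this limit.
\end{lemma}

\begin{proof}
Locally we may assume $0\le f_i^\epsilon\le1$. The form $T_\epsilon=dd^c\big(|p|^2+\sum_i f_i^\epsilon+\sum_i(f_i^\epsilon)^2\big)$ bounds $dd^cf_i^\epsilon$ and $df_i^\epsilon\wedge d^cf_i^\epsilon$. Replace the first-order factors, one at a time, by those of~$f^\delta$. By the Cauchy--Schwarz and Chern--Levine--Nirenberg inequalities, the error against a test form is at most a constant times the square root of
\[\sum_i\int\chi\, d(f_i^\epsilon-f_i^\delta)\wedge d^c(f_i^\epsilon-f_i^\delta)\wedge(T_\epsilon+T_\delta)^2,\]
where $\chi$ is a cut-off function. Integration by parts and the convergence in capacity of~$f^\epsilon$ show that this tends to zero with $\epsilon$ and~$\delta$. For fixed~$\delta$, the first-order factors are smooth, and the assertions are the convergence theorems of Bedford and Taylor~\cite{BT}.
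\end{proof}

Exterior derivatives and contractions commute with weak limits. By the last assertion of the lemma, an identity or inequality between expressions passes to the limit as soon as it holds for~$f^\epsilon$ wherever $(f^\epsilon,p)$ lies in a fixed neighborhood of the closure of the set of values of $(f,p)$.

\section{The Bergman kernel of the solutions}\label{sec:berg}

From now on, $X$ satisfies the hypotheses of the Main Theorem. Let $B_{jk}(p)$, $u(p)$ and $\beta(p)$ be the quantities attached to~$\Omega_p$, or equivalently to~$\widehat\Omega_p$. The function $u$ is finite everywhere, although we do not yet know that it is locally bounded below. Since $\Omega_{\phi_p(t)}=\Omega_p-t$, we have $B_{jk}=X^j\bar X^kB_{00}$ and $\beta=Xu$.

\begin{lemma}
The function $\log\|\sum\xi_j\delta_j\|_p^2=\log\sum\xi_j\bar\xi_kB_{jk}(p)$ is psh on $U\times\C^3$. For fixed~$\xi$ it has logarithmic growth.
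\end{lemma}

\begin{proof}
The set $\mathcal U=\{(t,p):t\in\Omega_p\}$ is open, so the function is upper semicontinuous by a normal family argument. The growth follows from the size of the disk contained in~$\Omega_p$.

The envelope of holomorphy of~$\mathcal U$ is a Stein domain spread over $\C\times U$. The flow extends to it with values in~$U$, because $U$ is closed in~$\C^N$. By the maximality of~$\phi_p$, the domain $\Omega_p$ is a connected component of the fiber over~$p$.

Take a holomorphic disk $\lambda\mapsto(p(\lambda),\xi(\lambda))$. Let $f$ be a form of norm one on $\Omega_{p(0)}$ that is extremal for the functional $\ell_0$, where $\ell_\lambda=\sum\xi_j(\lambda)\delta_j$. Extend it by zero to the other components of its fiber. The optimal $L^2$ extension theorem~\cite{GZ} provides a holomorphic family of forms $f_\lambda$ on the fibers, with $f_0=f$, such that the mean of $\|f_\lambda\|^2$ over the disk is at most one. Now
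\[\log|\ell_\lambda(f_\lambda)|^2\le\log\|\ell_\lambda\|^2+\log\|f_\lambda\|^2,\]
and the left side is subharmonic. Averaging and applying Jensen's inequality gives the submean inequality.
\end{proof}

By polarization, the $B_{jk}$ are linear combinations of locally bounded psh functions, so section~\ref{calc} applies to them. We regularize by convolution in flow boxes of~$X$. This preserves the plurisubharmonicity in the lemma and the relations $B_{jk}=X^j\bar X^kB_{00}$. On the intersection of a compact set with $\{u>-j\}$, the matrix $B$ stays in a compact set of positive definite matrices, by lemma~\ref{geom}. Expressions with denominators are defined on these sets by means of cut-off functions, and these sets exhaust~$U$.

We may therefore compute \emph{as if $B$ were smooth}, with $B^\natural$ in a slightly larger compact set than that of lemma~\ref{geom}. All the estimates below are understood in this way, and their constants depend only on that compact set. For psh functions of~$B$, the products so defined are the nonpluripolar ones.

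Define
\[\kappa=e^{-2u}X\bar Xu,\qquad q=X\beta-\beta^2,\qquad \theta=\frac{\partial\bar\beta}{\kappa e^{2u}},\]
\[\sigma=\db\partial u,\qquad \Lambda=\db\partial\beta-2\,\db\beta\wedge\partial u.\]
Then $\theta(X)=1$. The quantities $\kappa$ and $e^{-2u}|q|$ are invariant under M\"obius changes of the coordinate~$t$ that fix~$0$. Hence $\kappa$ and $1/\kappa$ are bounded, and $|q|\le Ce^{2u}$.

The determinant $G=B_{00}B_{11}-|B_{01}|^2=2\kappa e^{6u}$ has a psh logarithm. Put
\[S=dd^cu,\qquad \Theta=dd^c\big(2u+\log G+\log(G+e^{6u})\big).\]
The potential of~$\Theta$ is $14u+O(1)$. By monotonicity,
\begin{equation}\label{mass}
\int_U\Theta^k\wedge\omega^{3-k}=14^k\int_US^k\wedge\omega^{3-k}.
\end{equation}
We say that a form is \emph{dominated} by a semipositive $(1,1)$-form~$\Xi$ if its pointwise norm for the metric $\Xi+\epsilon\omega$ is bounded independently of $\epsilon>0$.

\begin{lemma}\label{dom}
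The forms $\sigma$, $e^u\theta$, $e^u\db\theta$, $d\kappa$, $e^{-u}\Lambda$ and $e^{-2u}\db q$ are dominated by~$\Theta$. The function $u^\flat=\log B_{11}-3u$ satisfies $|Xu^\flat|\le Ce^u$.
\end{lemma}

\begin{proof}
The holomorphic bundle spanned by $\delta_0$ and $\delta_1$ is Griffiths seminegative. Its curvature is therefore dominated by $dd^c\log G$, which is the opposite of its trace. The frame $e_0=\delta_0$, $e_1=\delta_1-2\beta\delta_0$ is orthogonal, with $\|e_0\|^2=e^{2u}$ and $\|e_1\|^2=2\kappa e^{4u}$. For the Chern connection,
\[\nabla e_0=2\,\partial u\,e_0+\theta\,e_1,\qquad \nabla^2e_0=2(\sigma-\db\beta\wedge\theta)\,e_0+\db\theta\,e_1.\]
The second component of the curvature shows that $e^u\db\theta$ is dominated. The sign of the first gives
\begin{equation}\label{schur}
\kappa e^{2u}\,i\theta\wedge\bar\theta\le S,
\end{equation}
so $e^u\theta$ is dominated, as is~$\sigma$.

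If $\psi_1$ and $\psi_2$ are psh with bounded difference, $d(\psi_1-\psi_2)$ is dominated by $dd^c\log(e^{\psi_1}+e^{\psi_2})$. Applied to $\log G$ and $6u$, this treats $d\kappa$. The identity $\bar\Lambda=-e^{2u}\db(\kappa\theta)$ then treats~$\Lambda$.

The quantity $e^{-2u}\Theta(X,\bar X)$ depends only on $(B_{jk})$ and is M\"obius invariant, so it is bounded. Since $\iota_X\Lambda=-\db q$, the form $e^{-2u}\db q$ is dominated.

Finally, differentiating the change of coordinate $t\mapsto\tau$ gives
\[\delta_1=e^{2u}(\delta_1^\natural+2\beta e^{-u}\delta_0^\natural),\qquad \delta_2-3\beta\delta_1=e^{3u}(\delta_2^\natural+3\beta e^{-u}\delta_1^\natural).\]
Thus $\|\delta_2-3\beta\delta_1\|\le Ce^u\|\delta_1\|$. Since $Xu^\flat=\langle\delta_2-3\beta\delta_1,\delta_1\rangle/\|\delta_1\|^2$, the last assertion follows.
\end{proof}

The last estimate is important because $\beta e^{-u}$ need not be bounded: the point $t=\infty$ may belong to~$\widehat\Omega_p$.

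\begin{lemma}\label{stokes}
Let $\Xi$ be one of $S$, $\Theta$ or $\Theta+dd^c\log B_{11}$, and let $1\le k\le3$.
\begin{enumerate}
\item If $\Xi^k\wedge\omega^{3-k}=0$, every expression of bidegree $(k,l)$ or $(l,k)$ that is dominated by~$\Xi$ vanishes.
\item There are cut-off functions $\chi_j\to1$, with compact support on which $u$ is bounded, such that
\[\int d\chi_j\wedge d^c\chi_j\wedge\Xi^{k-1}\wedge\omega^{3-k}\to0.\]
\item If an expression $\zeta$ of bidegree $(k,k-1)$ is dominated by~$\Xi$, and $\db\zeta\wedge\omega^{3-k}$ has finite mass, then $\int_U\db\zeta\wedge\omega^{3-k}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Diagonalize $\Xi$ with respect to~$\omega$ at a point. The product of the expression with a test form is bounded by
$C(\epsilon^{-1}\Xi^k\wedge\omega^{3-k}+\epsilon\,\Xi^l\wedge\omega^{3-l})$, for every $\epsilon>0$.

(2) Choose $m$ so that $\varphi=u-m\varrho\le-\varrho+C$. Let $\chi_j=\chi(\varphi/j)$, where $\chi$ vanishes on $(-\infty,-2]$ and equals one on $[-1,\infty)$. Let $F$ be convex, with $0\le F'\le1$ and $F''>0$ on $[-2,-1]$. The function $\psi_j=m\varrho+jF(\varphi/j)$ is psh, and $dd^c\psi_j\ge c\,j\,d\chi_j\wedge d^c\chi_j$. Since $\psi_j\le m\varrho+C_j$, monotonicity shows that the integral is $O(1/j)$.

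(3) The same diagonalization gives
\[|\db\chi_j\wedge\zeta\wedge\omega^{3-k}|\le C\big(\epsilon^{-1}d\chi_j\wedge d^c\chi_j\wedge\Xi^{k-1}+\epsilon\,\Xi^k\big)\wedge\omega^{3-k}.\]
Apply Stokes' theorem to $\chi_j\zeta\wedge\omega^{3-k}$. Let $j\to\infty$, and then $\epsilon\to0$.
\end{proof}

\section{Degeneracy of the curvature}\label{sec:bott}

\begin{proposition}\label{rank}
We have $\Theta^2\wedge\omega=0$.
\end{proposition}

\begin{proof}
Consider the $(1,1)$-forms
\[F_0=\sigma-\db\beta\wedge\theta,\qquad F_+=\db\theta,\qquad F_-=\Lambda-\db(q\theta).\]
They are the curvature components of a connection that extends the projective structure defined by time along the orbits. Since $X$ is holomorphic, $\iota_X\db=-\db\iota_X$, and thus $\iota_X$ annihilates all three. Using $\db\Lambda=2\,\db\beta\wedge\sigma$ and $(\db\beta\wedge\theta)^2=0$, we find
\begin{equation}\label{trans}
\Phi:=F_0^2-F_+\wedge F_-=\sigma^2-\db\eta,\qquad \eta=\theta\wedge\Lambda-q\,\theta\wedge\db\theta.
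\end{equation}
So $\Phi$ is $\db$-closed and $\iota_X\Phi=0$. By lemma~\ref{dom}, $\Phi$ and $\eta$ are dominated by~$\Theta$.

We first prove that $\Theta^3=0$. Let $h=Xu^\flat$, $\gamma=\db\partial u^\flat$ and $\alpha=\partial u^\flat-h\theta$. As $\alpha(X)=0$, the form $\Phi\wedge\db\alpha$ has top degree and is annihilated by~$\iota_X$, so it vanishes. Together with~(\ref{trans}), this gives
\[\sigma^2\wedge\gamma=\db\big(\eta\wedge\gamma+\Phi\wedge h\theta\big).\]
By lemma~\ref{dom}, the primitive is dominated by $\Theta+dd^c\log B_{11}$. Lemma~\ref{stokes}(3) gives $\int S^2\wedge dd^cu^\flat=0$, that is,
\[\int_US^2\wedge dd^c\log B_{11}=3\int_US^3.\]
On the other hand, $B_{11}\ge G/B_{00}=2\kappa e^{4u}$. By monotonicity, the left side is at least $4\int S^3$. Hence $S^3=0$, and $\Theta^3=0$ by~(\ref{mass}).

Now the form $e^u\theta\wedge\Phi$ has bidegree $(3,2)$ and is dominated by~$\Theta$. It vanishes by lemma~\ref{stokes}(1), and so does $\Phi=\iota_X(\theta\wedge\Phi)$. Thus $\sigma^2=\db\eta$. Lemma~\ref{stokes}(3) gives $\int S^2\wedge\omega=0$, and we conclude by~(\ref{mass}).
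\end{proof}

\section{A transverse projective structure}\label{sec:proj}

By proposition~\ref{rank} and lemma~\ref{stokes}(1), the forms $\theta\wedge F_+$, $\theta\wedge F_0$ and $\db\kappa\wedge\bar\theta$ vanish. Contracting the first two with~$X$, we obtain, on each set $\{u>-j\}$,
\begin{equation}\label{one}
\db\theta=0,\qquad S=\kappa e^{2u}\,i\theta\wedge\bar\theta,\qquad \db\kappa\wedge\bar\theta=0.
\end{equation}
These sets need not be open. The first equation means that
\[\db(\chi(u)\theta)=\db\chi(u)\wedge\theta\]
in the sense of distributions, for every smooth $\chi$ equal to~$0$ near $-\infty$ and to~$1$ near~$+\infty$. Here $\chi(u)\theta$ is locally square integrable, by~(\ref{schur}). To deduce that $\theta$ is holomorphic we use the following variant of Fuglede's theorem on finely holomorphic functions~\cite{Fu}.

\begin{lemma}\label{fine}
Let $v$ be an everywhere finite subharmonic function on a plane domain, and let $f$ be measurable. Suppose that, for all the integer translates $\chi$ of a function as above, $\chi(v)f\in L^2_{\rm loc}$ and $\db(\chi(v)f)=f\,\db\chi(v)$. Then $f$ agrees almost everywhere with a holomorphic function.
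\end{lemma}

\begin{proof}
Suppose that the closed set~$Z$ of points near which the conclusion fails is nonempty. The sets $\{v\ge-j\}$ are closed. By Baire's theorem, there are a disk~$D$ centered at a point of~$Z$ and an integer~$j$ such that $v\ge-j$ on $Z\cap D$.

A point where $v>c$ is the center of arbitrarily small circles on which $v>c$. We may therefore shrink $D$ so that $v>-j-1$ on~$\partial D$. For the same reason, each component $O_i$ of the open set $D\cap\{v<-j-2\}$ is relatively compact in $D\setminus Z$.

Take $\chi$ equal to one on $[-j-3,\infty)$. The function $v_i$ equal to $v$ on~$O_i$ and to $\max(v,-j-2)$ elsewhere is subharmonic, so $1-\chi(v_i)$ belongs to $W^{1,2}$. As $f$ is holomorphic near~$\overline{O_i}$, the compactly supported function $g_i=(1-\chi(v_i))f$ satisfies $\db g_i=-1_{O_i}f\,\db\chi(v)$. It is the Cauchy transform of the right side. Consequently
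\[\sum_i\|g_i\|_{L^1(D)}\le C\|f\,\db\chi(v)\|_{L^1(D)}<\infty.\]
Hence $f=\chi(v)f+\sum g_i$ is integrable on~$D$ and $\db f=0$, a contradiction.
\end{proof}

\begin{proposition}\label{dev}
The form $\theta$ is rational, and holomorphic on~$U$. There exist a domain $\Omega_0\subset\PP^1$, a group $\Gamma$ of M\"obius transformations preserving it, and a submersion $y:\widetilde U\to\Omega_0$ from the universal cover of~$U$, with monodromy group~$\Gamma$, such that:
\begin{enumerate}
\item $dy=y'\theta$, where $y'=Xy$;
\item $y(\phi_p(t))=g_p(t)$ for a M\"obius transformation~$g_p$, and $\widehat\Omega_p=g_p^{-1}(\Omega_0)$.
\end{enumerate}
In particular, $u=v(y)+\log|y'|$, where $e^{2v}$ is the Bergman kernel of~$\Omega_0$.
\end{proposition}

\begin{proof}
In a chart, Fubini's theorem and lemma~\ref{fine} show that the coefficients of~$\theta$ are holomorphic on almost every coordinate line. By~(\ref{schur}), $e^u|\theta|_\omega$ belongs to $L^2(\omega^3)$. A small negative power of the exponential of a quasi-psh function is integrable, so $e^{-\epsilon u}\in L^1(\omega^3)$ for small $\epsilon>0$. By H\"older's inequality, $|\theta|_\omega^\epsilon\in L^1(\omega^3)$ for a smaller~$\epsilon$. The submean inequality, applied in each variable in turn, shows that $\theta$ is locally bounded, hence holomorphic. The same integral bound gives polynomial growth at infinity, so $\theta$ is rational.

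Since $u$ is finite, the second equation of~(\ref{one}) holds on all of~$U$. Thus $S$ has locally bounded coefficients and $u$ is continuous. From $dS=0$ and $\theta\wedge S=0$ we get $\theta\wedge d\theta=0$. Let $\mathcal G$ be the foliation defined by~$\theta$, and $y$ a local submersive first integral. Then $dy=y'\theta$.

As $S$ is closed, $\kappa e^{2u}/|y'|^2$ depends only on~$y$. So does $\kappa$, by the third equation of~(\ref{one}). Hence $u=v(y)+\log|y'|$ for some function~$v$. It is real analytic because $u$ is real analytic along the orbits of~$X$. Differentiating twice along~$X$ gives
\begin{equation}\label{schw}
q/y'^2=v_{yy}-v_y^2+\{y;t\}/(2y'^2).
\end{equation}

It follows that $q/y'^2$ is holomorphic along the leaves of~$\mathcal G$. The globally defined smooth function $f=e^{-4u}|q|^2$ is thus bounded and psh along these leaves, so $dd^cf\wedge S\ge0$. Integration by parts gives
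\[\int\chi_j^2\,df\wedge d^cf\wedge S\wedge\omega\le4\int f^2\,d\chi_j\wedge d^c\chi_j\wedge S\wedge\omega.\]
The right side tends to zero by lemma~\ref{stokes}(2). So $f$, and hence $q/y'^2$, is constant along the leaves. By~(\ref{schw}), $\{y;t\}/y'^2$ is a holomorphic function of~$y$. Solving a Schwarzian equation, we may replace $y$ by a first integral with $\{y;t\}=0$. Such a first integral is unique up to M\"obius transformations, so it continues to a map $\widetilde U\to\PP^1$ with M\"obius monodromy.

Write $y(\phi_p(t))=g_p(t)$. The Bergman kernel of $g_p(\widehat\Omega_p)$ equals $e^{2v}$ near~$y(p)$. For $p'$ close to~$p$, the kernels of $g_p(\widehat\Omega_p)$ and $g_{p'}(\widehat\Omega_{p'})$ therefore agree on an open set. They are real analytic and, by lemma~\ref{geom}, tend to infinity at the respective boundaries. The component of the intersection that contains this open set is then closed in both domains, and the domains coincide. Hence $\Omega_0=g_p(\widehat\Omega_p)$ is independent of $p\in\widetilde U$.
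\end{proof}

\section{The automorphic function}\label{sec:aut}

It remains to show that $\Gamma$ is discrete and to identify~$X$. Put $b=Xy'/(2y')$. Then $Xb=b^2$, and $g_p(t)=y+y't/(1-bt)$.

\subsection{The Lie algebra}
Define rational forms $\theta_0=L_X\theta$ and $\theta_1=\frac12L_X\theta_0$. Direct computation gives
\[\theta_0=\frac{dy'}{y'}-2b\,\theta,\qquad \theta_1=db-b\,\theta_0-b^2\theta,\qquad L_X\theta_1=0,\]
\[d\theta=\theta\wedge\theta_0,\qquad d\theta_0=2\,\theta\wedge\theta_1,\qquad d\theta_1=\theta_0\wedge\theta_1.\]

\begin{lemma}\label{indep}
The form $\theta\wedge\theta_0\wedge\theta_1=y'^{-2}\,dy\wedge dy'\wedge db$ is not identically zero.
\end{lemma}

\begin{proof}
We first show that $\Gamma$ has no fixed point in~$\PP^1$. Otherwise, put this point at infinity. If $\infty\in\Omega_0$, the Green function with pole at~$\infty$ is $\Gamma$-invariant. Its opposite, composed with~$y$, is a nonconstant negative psh function on~$U$, which is impossible. If $\infty\notin\Omega_0$, the form $\partial(v(y))$ is single-valued, and is dominated by~$S$ by lemma~\ref{geom}. Lemma~\ref{stokes}(3) then gives $\int S\wedge\omega^2=0$, contradicting~(\ref{one}).

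Suppose now that the form vanishes. Contracting with~$X$ gives $\theta_0\wedge\theta_1=0$. The equivariant function $w=g_p(\infty)=y-y'/b$ satisfies $dw=y'\theta_1/b^2$. If $\theta_1=0$, then $w$ is constant (possibly infinite) and is fixed by~$\Gamma$.

So $\theta_1\ne0$ and $\theta_0=a\theta_1$ with $a$ rational. The equations above give $Xa=2$, $d\theta_1=0$ and $2\theta=da+c\,\theta_1$, where $c$ is rational and $Xc=2a$. By theorem~\ref{surf}, $X$ has no nonconstant rational first integral, so $c-a^2/2$ is constant. Writing locally $\theta_1=d\tau$, we see that $\mathcal G$ is given by a Riccati equation for $a$ as a function of~$\tau$, with constant coefficients. It has a first integral $m_\tau(a)$, where $(m_\tau)$ is a one-parameter group of M\"obius transformations. This first integral is a M\"obius function of~$t$ along the orbits of~$X$, hence a M\"obius function of~$y$. Therefore $\Gamma$ is conjugate to a subgroup of $(m_\tau)$ and has a fixed point, a contradiction.
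\end{proof}

Let $(X,H,Y)$ be the frame of rational vector fields dual to $(\theta,\theta_0,\theta_1)$. It spans a Lie algebra isomorphic to $\mathfrak{sl}(2,\C)$. Normalize so that $\infty\notin\Omega_0$. In the coordinates $(y,y',b)$,
\[X=y'\partial_y+2by'\partial_{y'}+b^2\partial_b,\qquad H=y'\partial_{y'}+b\,\partial_b,\qquad Y=\partial_b.\]
The fields $H$ and $Y$ generate~$\mathcal G$. Changing the branch of~$y$ multiplies $y'$ by a unit, and adds to~$b$ the product of $y'$ and a holomorphic function of~$y$.

\subsection{Horizontal subvarieties}
Choose a smooth projective model~$M$ in which $D=M\setminus U$ has simple normal crossings. Lift $y$ to a map $z$ from $\widetilde U$ to the unit disk, the universal cover of~$\Omega_0$. Let $D_0$ be the union of the components of~$D$ around which $z$ has nontrivial monodromy, or across which it extends with a constant value. Outside~$D_0$, the branches of~$z$ and~$y$ extend holomorphically, with values in the disk and in~$\Omega_0$.

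A subvariety is \emph{horizontal} if it is not contained in~$D_0$ and $y$ is nonconstant on it. It is \emph{vertical} otherwise. A subscript~$h$ denotes the horizontal part of a divisor. The next lemma is in the spirit of Touzet's study of transversely hyperbolic foliations~\cite{To}.

\begin{lemma}\label{class}
There is a real divisor class $K$ on~$M$ such that:
\begin{enumerate}
\item $K\cdot c>0$ for horizontal curves~$c$, and $K\cdot c=0$ for vertical ones;
\item $K+\operatorname{div}(y')_h$ is numerically a combination of vertical divisors;
\item $K^2\equiv0$.
\end{enumerate}
The class of a model dominating $M$ is the pullback of~$K$.
\end{lemma}

\begin{proof}
Let $S_0=-dd^c\log(1-|z|^2)$, which is smooth outside~$D_0$. Let $W$ be a component of~$D_0$ and $\mathcal N$ a tubular neighborhood of~$W$. The meridian of~$W$ is central in $\pi_1(\mathcal N\setminus D)$. By Schwarz's lemma, its monodromy is not hyperbolic.

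If this monodromy is trivial or elliptic, the monodromy of $\mathcal N\setminus D$ fixes a point of the disk, which we take to be~$0$. Then $|z|^2$ extends to a psh function smaller than one on~$\mathcal N$, and $f=-\log(1-|z|^2)$ is a locally bounded potential of~$S_0$ there.

If it is parabolic, use the upper half-plane model, in which the monodromy of $\mathcal N\setminus D$ consists of translations. Then $-\operatorname{Im}z$ extends to a negative psh function, and $f=-\log\operatorname{Im}z$ is a psh potential on~$\mathcal N$.

In both cases $f$ has zero Lelong numbers, as do its restrictions to curves not contained in~$D_0$. So $S_0$ extends to a closed positive current with no mass on~$D$. Let $K$ be the class of $S_0/\pi$. It vanishes on each component of~$D_0$, and its degree on any other curve is the integral of $S_0/\pi$. This proves~(1). The potentials pull back to potentials of the same kind, which gives the last assertion.

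If $\lambda$ is the Poincar\'e density of~$\Omega_0$, then $\log(\lambda(y)|y'|)$ is a single-valued potential of~$S_0$ on~$U$, of logarithmic growth. The Poincar\'e--Lelong formula gives~(2).

For (3), restrict to a general ample surface. The potentials~$f$ belong to $W^{1,2}_{\rm loc}$: they are locally bounded, or satisfy $df\wedge d^cf\le dd^cf$. In dimension two, $(dd^cf)^2$ is then defined and is the limit of $(dd^c\max(f,-j))^2$~\cite{Bl}. These measures do not charge~$D$, and they vanish outside~$D$ because $f$ is a function of~$z$. So $K^2$ has degree zero on the surface. Since $K$ is nef, $K^2\equiv0$.
\end{proof}

Consider the multivalued map $\Psi=[1:y':b]$, with values in~$\PP^2$. For a rational vector field~$V$ with $\theta(V)\not\equiv0$,
\begin{equation}\label{rat}
y'=\frac{Vy}{\theta(V)},\qquad b=r_V+\frac{V^2y}{2(Vy)^2}\,y',
\end{equation}
where
\[r_V=-\frac{1}{2\theta(V)}\Big(\frac{V(\theta(V))}{\theta(V)}+\theta_0(V)\Big)\]
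is a rational function. Choose finitely many~$V$ such that, at each point of $M\setminus D_0$ where $dy\ne0$, one of them is holomorphic with $Vy\neq0$. Resolve the rational maps $[1:1/\theta(V):r_V]$, shrinking $U$ if necessary. Horizontal curves of the new model map onto horizontal curves, by lemma~\ref{class}. By~(\ref{rat}), we may thus suppose that \emph{$\Psi$ is holomorphic at the generic point of every horizontal curve}.

Let $A$ be the horizontal part of the polar divisor of the pair $(y',b)$, and let $Z=A+\operatorname{div}(y')_h$. These effective divisors do not depend on the branch. Near the generic point of a horizontal curve they are the pullbacks by~$\Psi$ of the line at infinity and of the line $y'=0$. A horizontal prime divisor is \emph{contracted} if $\Psi$ is locally a function of~$y$ on it.

\begin{lemma}\label{mov}
The curve class $T=K\cdot A$ satisfies $T\cdot W\ge0$ for every prime divisor~$W$, with equality if $W$ is vertical or contracted. Moreover, $T\cdot A>0$.
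\end{lemma}

\begin{proof}
By lemma~\ref{class}, $T\cdot W=K\cdot A\cdot W=K\cdot Z\cdot W$, and this is zero for vertical~$W$. Let $W$ be horizontal.

If $W\not\subset A$, the cycle $A\cdot W$ is effective, so $T\cdot W\ge0$. If in addition $W$ is contracted, this cycle has no horizontal component: otherwise $\Psi|_W$, a function of~$y$, would take all its values in the line at infinity. So $T\cdot W=0$. The same argument applies if $W\not\subset Z$.

If $W\subset A\cap Z$, then $\Psi(W)=[0:0:1]$. Let $s_A$ be the canonical section of $\mathcal O(A)$. By~(\ref{rat}), $s_Ab|_W=s_Ar_V|_W$ for a suitable~$V$. This is a rational section of $\mathcal O(A)|_W$ with neither zeros nor poles along horizontal curves. Again $T\cdot W=0$.

For the last assertion, let $\psi=\log(1+B_{00}+B_{11})$, a smooth psh function of logarithmic growth on~$U$. We have
\[B_{00}=e^{2v}|y'|^2,\qquad B_{11}=4|b+v_yy'|^2B_{00}+2\kappa B_{00}^2,\]
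where $v$ and $\kappa$ are functions of~$y$. The form $dd^c\psi$ is locally bounded below by a positive multiple of $S+du\wedge d^cu+dd^c\log B_{11}$. The first term is positive on the direction of~$y$; the second on that of~$y'$, when $y$ is fixed; and the third on that of~$b$, when $y$ and $y'$ are fixed. By lemma~\ref{indep}, $dd^c\psi$ is positive definite on a nonempty open set.

Moreover, $\psi\ge0$, and $\psi$ is bounded near the generic point of every horizontal divisor not in~$A$. The extension of $dd^c\psi$ by zero is therefore cohomologous to an effective real divisor~$E$ whose horizontal components lie in~$A$. By Boucksom's criterion~\cite{Bo}, $E$ is big.

For an ample class~$L$ we have $K\cdot E\cdot L>0$, since $K$ is nef and nonzero. Hence $T\cdot L>0$ and $T\ne0$. As $T$ is nonnegative on effective divisors and $E$ is big, $T\cdot E>0$. It follows that $T\cdot A>0$.
\end{proof}

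\subsection{End of the proof of the Main Theorem}
Let $W$ be a horizontal prime divisor that is not contracted. At its generic point, the map $(y,\Psi)$ has the local form $(x_1,x_2,x_3)\mapsto(x_1,x_2,x_3^e)$, with $W=\{x_3=0\}$.

We claim that \emph{$e=1$ unless $W\subset A\cup Z$}. Suppose that $e>1$ and $W\not\subset A\cup Z$. If the vector field $y'\partial_y+2by'\partial_{y'}+b^2\partial_b$ is transverse to the image of~$W$, the solutions of~$X$ near~$W$ have branch points of order~$e$. This contradicts semicompleteness. If it is tangent, $X$ is holomorphic at the generic point of~$W$ and tangent to it, and its restriction to~$W$ is semicomplete. By theorem~\ref{surf}, a general solution in $W\setminus D_0$ is defined outside a countable set. Along this solution, $y$ is a nonconstant M\"obius function of~$t$ with values in~$\Omega_0$. This is impossible, since $\PP^1\setminus\Omega_0$ is uncountable. The claim is proved.

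On~$\PP^2$, the vector fields $H$ and $Y$ are holomorphic, tangent to the line $y'=0$, and zero on the line at infinity. So, on~$M$, they have no pole along a noncontracted horizontal divisor, and they vanish along the noncontracted components of~$A$. By lemma~\ref{mov},
\[T\cdot\operatorname{div}(H)>0,\qquad T\cdot\operatorname{div}(Y)>0.\]
The tangent sheaf of~$\mathcal G$ contains $\mathcal O(\operatorname{div}H)\oplus\mathcal O(\operatorname{div}Y)$ as a subsheaf of full rank. All its nonzero torsion-free quotients thus have positive degree with respect to the movable class~$T$. By the theorem of Campana and P\u aun~\cite[Thm.~1.1]{CP}, a foliation with this property has algebraic leaves. Hence $\mathcal G$ is defined by a rational map $f:M\dashrightarrow C$ onto a smooth projective curve, with irreducible general fiber.

The function $y$ descends to a local biholomorphism from the universal cover of a Zariski-open set $C^\circ\subset C$ to~$\Omega_0$, with monodromy group~$\Gamma$. For a general~$p$, write $f\circ\phi_p=J\circ g_p$. The map $J$ is single-valued on the complement in~$\Omega_0$ of a relatively closed polar set, and it is a local inverse of~$y$. Such polar sets do not disconnect. By analytic continuation, $J\circ y$ is the covering projection onto~$C^\circ$ wherever it is defined. Therefore $J$ is $\Gamma$-invariant.

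Since $J$ is nonconstant, $\Gamma$ is discrete, and so it acts properly discontinuously on the hyperbolic domain~$\Omega_0$. The map $C^\circ\to\Omega_0/\Gamma$ induced by~$y$ is injective outside a polar set, hence injective. At each puncture it either extends or is proper. It follows that $\Omega_0/\Gamma$ is $C$ minus a finite set, and that $J$ is the quotient map. The group~$\Gamma$, a quotient of $\pi_1(C^\circ)$, is finitely generated. As $\Omega_0/\Gamma$ has finite type and $\PP^1\setminus\Omega_0$ is perfect, $\Omega_0$ is a full component of the domain of discontinuity, and $\Gamma$ is nonelementary.

Sending $p$ to the $2$-jet of $f\circ\phi_p$ at~$0$ defines a rational map $M\dashrightarrow M_C$. It is dominant by lemma~\ref{indep}, and maps $X$ to~$X_\Gamma$. Over a small general disk in~$C$, it is the map $(y,y',b)$. By the claim above, it is unramified in codimension one over $\{y'\in\C^*,\ b\in\C\}$. By purity of the branch locus, it is birational there to the cyclic cover that extracts an $m$th root of~$y'$.

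Choose a general $p$ for which $g_p(\infty)\in\Omega_0$ lies over this disk. The domain $\Omega_p$ contains arbitrarily large circles centered at~$0$. Along such a circle, $y$ is almost constant, while $y'(t)=y'(0)/(1-b(0)t)^2$ turns twice around the origin. Since $\phi_p$ is single-valued, $m$ divides~$2$. The assertion about $\Sigma_p$ is part of proposition~\ref{dev}. The Main Theorem is proved.\qed

\section{Final comments and examples}

The vector fields in the Main Theorem are nilpotent elements of $\mathfrak{sl}(2,\C)$. The semisimple ones show the role of the common constant of uniform perfectness.

\begin{example}\label{ex:exp}
Let $\Omega_0$ be a disk. The maps $t\mapsto J(g(e^t))$, with $g$ a M\"obius transformation, are the solutions of $\{f;t\}+R(f)f'^2=-\frac12$, and this equation is semicomplete. Suppose that $g^{-1}(\PP^1\setminus\Omega_0)$ is a small disk centered at~$1$. Then $\Sigma_p$ consists of~$\infty$ and the translates of a small oval by $2i\pi\mathbf Z$. Each of these sets is uniformly perfect, but the constants tend to infinity as the disk shrinks. In particular, they are not all M\"obius equivalent.
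\end{example}

We do not know whether these and their finite covers are the only other semicomplete vector fields on threefolds whose general solution has a natural boundary.

The first step in the proof of proposition~\ref{rank} uses that $\Phi\wedge\db\alpha$ has top degree. In higher dimensions the conclusion itself fails.

\begin{example}\label{ex:five}
Let $Q$ be a smooth compact quotient of the ball in~$\C^2$ that carries a nonzero holomorphic one-form~$\nu$~\cite{Ka}. The projectivized tangent bundle $N$ of~$Q$ has a holomorphic foliation~$\mathcal F$ by lifts of complex geodesics. Its canonical bundle $K_{\mathcal F}$ is the tautological one, which is ample because the cotangent bundle of~$Q$ is.

The universal cover of a leaf~$\ell$ is a disk with a coordinate~$z$, on which $\nu$ induces a form $\nu_\ell(z)dz$. The hyperbolic norms of these forms are uniformly bounded. Fix a small $\epsilon\neq0$. By the Ahlfors--Weill theorem~\cite{AW}, every solution $t(z)$ of $\{t;z\}=\epsilon\nu_\ell^2$ maps the disk injectively onto a quasidisk.

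These solutions define a holomorphic projective structure along~$\mathcal F$. Let $M\to N$ be the bundle of their $2$-jets that vanish at the base point. It is an algebraic fivefold, and translation in~$t$ defines an algebraic vector field~$X$ on it. The solutions of~$X$ are the inverses of the maps $t(z)$. So $X$ is semicomplete and every $\widehat\Omega_p$ is a quasidisk.

These quasidisks are not all M\"obius equivalent. Suppose that they were. Then the differentials $\nu_\ell^2dz^2$ would all be equivalent under automorphisms of the disk, and none would be zero. Regard $\nu$ as a section of $K_{\mathcal F}$, and let $W$ be a component of its zero divisor. Let $k$ be the order of the first leafwise derivative of~$\nu$ that does not vanish identically on~$W$. This derivative is a holomorphic section of $K_{\mathcal F}^{k+1}|_W$. Its hyperbolic norm takes only countably many values, since a single $\nu_\ell$ has countably many zeros. The norm is thus a nonzero constant, so $K_{\mathcal F}^{k+1}|_W$ is trivial. This contradicts ampleness.
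\end{example}

Whether connected natural boundaries move by M\"obius transformations in dimension four remains open.

\begin{thebibliography}{99}

\bibitem{AW} L.~Ahlfors and G.~Weill, \emph{A uniqueness theorem for Beltrami equations}, Proc. Amer. Math. Soc. \textbf{13} (1962), 975--978.

\bibitem{BT} E.~Bedford and B.~A.~Taylor, \emph{Fine topology, \v Silov boundary, and $(dd^c)^n$}, J. Funct. Anal. \textbf{72} (1987), 225--251.

\bibitem{Be} B.~Berndtsson, \emph{Subharmonicity properties of the Bergman kernel and some other functions associated to pseudoconvex domains}, Ann. Inst. Fourier \textbf{56} (2006), 1633--1662.

\bibitem{BJ} C.~Bishop and P.~Jones, \emph{Hausdorff dimension and Kleinian groups}, Acta Math. \textbf{179} (1997), 1--39.

\bibitem{Bl} Z.~B\l ocki, \emph{On the definition of the Monge--Amp\`ere operator in $\C^2$}, Math. Ann. \textbf{328} (2004), 415--423.

\bibitem{Bo} S.~Boucksom, \emph{On the volume of a line bundle}, Internat. J. Math. \textbf{13} (2002), 1043--1063.

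\bibitem{Br} M.~Brunella, \emph{Subharmonic variation of the leafwise Poincar\'e metric}, Invent. Math. \textbf{152} (2003), 119--148.

\bibitem{CP} F.~Campana and M.~P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES \textbf{129} (2019), 1--49.

\bibitem{Can} R.~Canary, \emph{The Poincar\'e metric and a conformal version of a theorem of Thurston}, Duke Math. J. \textbf{64} (1991), 349--359.

\bibitem{Ch} J.~Chazy, \emph{Sur les \'equations diff\'erentielles du troisi\`eme ordre et d'ordre sup\'erieur dont l'int\'egrale g\'en\'erale a ses points critiques fixes}, Acta Math. \textbf{34} (1911), 317--385.

\bibitem{DDL} T.~Darvas, E.~Di Nezza and C.~H.~Lu, \emph{Monotonicity of nonpluripolar products and complex Monge--Amp\`ere equations with prescribed singularity}, Anal. PDE \textbf{11} (2018), 2049--2087.

\bibitem{DG} B.~Deroin and A.~Guillot, \emph{Foliated affine and projective structures}, Compos. Math. \textbf{159} (2023), 1153--1187.

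\bibitem{Fu} B.~Fuglede, \emph{Sur les fonctions finement holomorphes}, Ann. Inst. Fourier \textbf{31} (1981), no.~4, 57--88.

\bibitem{GZ} Q.~Guan and X.~Zhou, \emph{A solution of an $L^2$ extension problem with an optimal estimate and applications}, Ann. of Math. \textbf{181} (2015), 1139--1208.

\bibitem{G07} A.~Guillot, \emph{Sur les \'equations d'Halphen et les actions de $\mathrm{SL}_2(\C)$}, Publ. Math. IH\'ES \textbf{105} (2007), 221--294.

\bibitem{G12} A.~Guillot, \emph{The geometry of Chazy's homogeneous third-order differential equations}, Funkcial. Ekvac. \textbf{55} (2012), 67--87.

\bibitem{G18} A.~Guillot, \emph{Quadratic differential equations in three variables without multivalued solutions: Part~I}, SIGMA \textbf{14} (2018), 122.

\bibitem{G19} A.~Guillot, \emph{Meromorphic vector fields with single-valued solutions on complex surfaces}, Adv. Math. \textbf{354} (2019), 106742.

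\bibitem{GR} A.~Guillot and J.~Rebelo, \emph{Semicomplete meromorphic vector fields on complex surfaces}, J. Reine Angew. Math. \textbf{667} (2012), 27--65.

\bibitem{Ka} D.~Kazhdan, \emph{Some applications of the Weil representation}, J. Analyse Math. \textbf{32} (1977), 235--248.

\bibitem{Po} Ch.~Pommerenke, \emph{Uniformly perfect sets and the Poincar\'e metric}, Arch. Math. \textbf{32} (1979), 192--199.

\bibitem{To} F.~Touzet, \emph{On the structure of codimension 1 foliations with pseudoeffective conormal bundle}, in Foliation theory in algebraic geometry, Springer, 2016, 157--216.

\end{thebibliography}

\end{document}
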